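\documentclass[a4paper]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{example*}{Examples}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
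\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PGL}{PGL}

\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\bA{{\mathbb A}}
\def\bC{{\mathbb C}}
\def\bG{{\mathbb G}}
\def\bP{{\mathbb P}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\sltwo{\mathfrak{sl}_2}

\begin{document}
\title[Birational types of moduli of bundles]{Birational types of moduli of vector bundles and isogenies of Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the birational type of the moduli of stable bundles on a curve depends on the curve, in case the greatest common divisor of rank and degree is $2$. Up to stable birational equivalence, the coarse moduli spaces with varying determinant are classified by the unpolarized Jacobian, and the moduli stacks with fixed determinant are classified by the Jacobian up to isogenies of odd degree. In any fixed rank $r\geq 44$ the same holds for birational equivalence.
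\end{abstract}
\maketitle

The problem of describing the function fields of the moduli spaces of stable vector bundles on a curve $C$ has been solved by King and Schofield \cite{KS} if rank and degree are coprime. In this case the moduli space is birational to the product of the Jacobian with an affine space, and the moduli space with fixed determinant is rational. In general they reduce the problem to bundles of rank $h$ and degree $0$, where $h$ is the greatest common divisor of rank and degree. Their reduction respects a natural Brauer class, so that it is really a statement on moduli stacks, as explained by Hoffmann \cite{Hoffmann}.

This leaves open how the birational type depends on $C$ if $h\geq 2$. The biregular question is answered by Torelli theorems: in genus $\geq 3$ the moduli space of semistable bundles with fixed determinant determines the curve \cite{KP}, and for $\SL_2$-bundles in genus $2$ there is a Torelli theorem for the stack \cite{GGL}. In this article we answer the birational question for $h=2$.

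Let us fix some notation. Let $C$ be a smooth projective curve of genus $g\geq 2$ over a field $k$ of characteristic $\neq 2$, with Jacobian $J$. We write $U_C(r,d)$ for the coarse moduli space of stable bundles of rank $r$ and degree $d$, and $M_C(r,L)\subset U_C(r,d)$ for the subspace of bundles with determinant $L$. The stack of these bundles is a $\bG_m$-gerbe over $M_C(r,L)$, and we denote its Brauer class by $\alpha$. Two pairs $(M,\alpha)$ and $(M',\alpha')$ are called {\em birational} if there is a $k$-isomorphism $k(M)\cong k(M')$ taking $\alpha$ to $\alpha'$, i.e., if the gerbes are birational. They are {\em stably birational} if this holds after multiplying $M$ and $M'$ by affine spaces. Throughout, $C'$ is a second curve, with Jacobian $J'$.

Our main results are the following:

\begin{theorem}\label{fixed}
Let $k$ be algebraically closed, let $C,C'$ have genus $\geq 2$ and assume $\gcd(r,\deg L)=\gcd(r',\deg L')=2$. Then $(M_C(r,L),\alpha)$ and $(M_{C'}(r',L'),\alpha')$ are stably birational if and only if there is an isogeny $J\to J'$ of odd degree.

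If this is the case and $r=r'\geq 44$, then the two pairs are birational.
\end{theorem}

If the determinant is allowed to vary, the Brauer class is not needed:

\begin{theorem}\label{varying}
Let $k$ be algebraically closed, let $C,C'$ have genus $\geq 2$ and assume $\gcd(r,d)=\gcd(r',d')=2$. Then the varieties $U_C(r,d)$ and $U_{C'}(r',d')$ are stably birational if and only if $J$ and $J'$ are isomorphic as unpolarized abelian varieties.

If this is the case and $r=r'\geq 44$, then the two varieties are birational.
\end{theorem}

Both theorems are deduced from a result in rank two, which holds over any ground field of characteristic $\neq 2$:

\begin{theorem}\label{ranktwo}
Let $C,C'$ be curves of genus $\geq 2$ over $k$, each having a rational point.
\begin{enumerate}
\item Let $\varphi\colon J\to J'$ be an isogeny of odd degree, $L\in J(k)$ and $L'=\varphi(L)$. Then $(M_C(2,L)\times\bA^m,\alpha)$ and $(M_{C'}(2,L')\times \bA^m,\alpha')$ are birational for $m=925g+20$.
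\item If $(M_C(2,\cO),\alpha)$ and $(M_{C'}(2,\cO),\alpha')$ are stably birational, then there is an isogeny $J\to J'$ of odd degree.
\end{enumerate}
\end{theorem}

Note that $m$ does not depend on the degree of $\varphi$. We have not tried to optimize the constants. Here are some special cases.

\begin{example*}
\begin{enumerate}
\item If $C$ is a smooth plane quartic over $\bC$, then $M_C(2,\cO)$ is an open subset of the Coble quartic in $\bP^7$ \cite{NR}. Since $\Sp_6(\bZ[1/3])$ is dense in $\Sp_6(\bR)$, Theorem \ref{fixed} shows that every stable birational equivalence class of Coble quartics is dense in the moduli space of curves of genus $3$, for the analytic topology.
\item Let $k$ be a number field. By Faltings' theorem \cite{Faltings}, $\Hom(J,J')\otimes\bZ_2$ is the group of Galois equivariant maps between the $2$-adic Tate modules. So Theorem \ref{ranktwo} says that for curves with a rational point the pairs $(M_C(2,\cO),\alpha)$ are classified, up to stable birational equivalence, by the Galois module $T_2J$.
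\item The Coble quartic of Klein's curve is stably birational to the hypersurface
$$ z^2=\det\begin{pmatrix} p(x_1)& w_3& w_2\\ w_3& p(x_2)& w_1\\ w_2& w_1& p(x_3)\end{pmatrix},\qquad p(x)=x^3-35x+98,$$
in $\bA^7_\bC$, see Section \ref{elliptic}.
\end{enumerate}
\end{example*}

Let us also say what we do not prove. Our method is restricted to $h=2$. The ``only if'' part of Theorem \ref{fixed} needs the Brauer class, and we do not decide whether the varieties $M_C(2,\cO)$ are rational for $g\geq 3$.

To explain the proof, consider bundles with a fixed Brauer class, given by a quaternion algebra $D$ with conic $Q$. These are the modules of rank one over $D\otimes\cO_C$. Such a module has a class in the Chow group of zero-cycles of degree $0$ on $C\times Q$, and this group only depends on $J$. The relation between zero-cycles on conic bundles and reduced norms is well known, see e.g.\ \cite{CTS}. By itself it only produces rational maps between the moduli spaces in both directions, with no control over their fibres. The main point of this article is that the equality of two classes is witnessed by a variety of bounded dimension which is {\em rational} over every field over which the classes agree. This variety is a space of isotropic sections of a quadratic bundle of rank $8$. We parametrize it by means of a Lagrangian subbundle, and we bound the degree of this subbundle by a version of Cassels' theorem on small zeros \cite{Cassels}, \cite{Pfister}. Linear subspaces in intersections of quadrics are used in a similar spirit in the proof of the rationality of universal torsors over Ch\^atelet surfaces \cite{CTSSD}. If one of the two modules is allowed to vary, the same variety can instead be parametrized by Hecke modifications. Comparing the two parametrizations gives the birational maps.

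\medskip
\noindent {\bf Notations:} All fields have characteristic $\neq 2$. A curve is smooth, projective, geometrically connected, of genus $g\geq 1$ and equipped with a rational point $x_0$. In particular $J(K)=\Pic^0(C_K)$ for every extension $K$ of the ground field. For a vector bundle $\cF$ we put $\cF(m):=\cF\otimes\cO(mx_0)$.

Recall that semistability is invariant under field extensions. Over an algebraically closed field, if all quotient line bundles of $\cF$ have degree $\geq 2g$, then $H^1(\cF)=0$ and $\cF$ is globally generated.

\section{Preliminaries on quaternionic line bundles}\label{prel}

Let $F$ be a field, $C$ a curve over $F$ and $D$ a quaternion algebra over $F$, possibly split. We denote by $Q$ the conic of $2$-dimensional left ideals of $D$. The letter $K$ will denote a field extension of $F$.

Let $y\in C_K$ be a closed point such that $D\otimes K(y)$ is a division algebra. The norm form is anisotropic modulo $y$, so for $0\neq d\in D\otimes K(C)$ with coordinates $d_1,\dots,d_4$ in an $F$-basis of $D$ we have
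\begin{equation}\label{valuation}
v_y(\Nrd d)=2\min_i v_y(d_i).
\end{equation}
Let $\Div^D(C_K)$ be the group of divisors of degree $0$ which have even multiplicity at all such points $y$. We define
$$ A_C(K):=\Div^D(C_K)\,/\,\dv\Nrd (D\otimes K(C))^\times .$$
There is an obvious map $A_C(K)\to J(K)$, which is bijective if $D_K$ is split. We denote its fibre over $L\in J(F)$ by $A_C^L(K)$ and its kernel by $A^0_C(K)$. All of these are functors of $K$.

\begin{lemma}\label{classgroup}
\begin{enumerate}
\item Push-forward to $C$ identifies the degree $0$ part of the group $\CH_0((C\times Q)_K)$ with $A_C(K)$. In particular $A_C(K)\to A_C(K(t))$ is bijective.
\item Every homomorphism $\varphi\colon J\to J'$ lifts to a homomorphism of functors $\varphi_*\colon A_C\to A_{C'}$. This construction is additive in $\varphi$ and compatible with identities and composition.
\item If $\varphi$ is an isogeny of odd degree, then $\varphi_*\colon A_C^L\to A_{C'}^{\varphi(L)}$ is an isomorphism of functors.
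\end{enumerate}
\end{lemma}

\begin{proof}
(1) The degrees of the closed points of a conic generate $\bZ$ if the conic is split and $2\bZ$ otherwise. Thus the cycles of degree $0$ map onto $\Div^D(C_K)$. A cycle which maps to the zero divisor is a sum of cycles of degree $0$ on fibres $Q_{K(y)}$, so it is rationally trivial. If $f$ is a rational function on an integral curve $W\subset (C\times Q)_K$, then $\dv f$ maps to $0$ if $W$ lies in a fibre and to $\dv\Nm_{K(W)/K(C)}(f)$ otherwise. The norms from finite splitting fields of a central simple algebra generate its group of reduced norms (\cite{GS}, Section 2.6). So the rationally trivial cycles map onto $\dv\Nrd(D\otimes K(C))^\times$, which proves the first claim. The second follows, since Chow groups are invariant under purely transcendental extensions.

(2) As the curves have rational points, $\varphi$ is induced by a divisor class on $C\times C'$, unique up to pull-backs from $C$ and $C'$. This class acts as a correspondence $\CH_0((C\times Q)_K)\to\CH_0((C'\times Q)_K)$. A pull-back from $C$ acts by zero for dimension reasons. The action of a pull-back from $C'$ factors through $\CH_0(Q_K)\subset \bZ$, so it vanishes on cycles of degree $0$. Hence $\varphi_*$ is well defined, and its properties follow from those of correspondences.

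(3) Let $e$ be the degree of $\varphi$ and choose $\psi$ with $\psi\varphi=e$ and $\varphi\psi=e$. The group $A_C^0(K)$ is killed by $2$, because $2\dv f=\dv\Nrd f$ for $f\in K(C)^\times$. So $\varphi_*$ and $\psi_*$ are inverse isomorphisms between $A^0_C(K)$ and $A^0_{C'}(K)$. The two sets in question are either empty or cosets of these groups. It remains to show that $A^L_C(K)\neq\emptyset$ if $A_{C'}^{\varphi(L)}(K)\neq\emptyset$. Applying $\psi_*$ we see that $eL$ lies in the image of $A_C(K)\to J(K)$. This image contains $2J(K)$, so it contains $L$.
\end{proof}

Write $\cD:=D\otimes\cO_C$. A locally free right $\cD$-module $E$ of rank one is the same as a $\cD^\times$-torsor. Applying $\Nrd\colon\cD^\times\to\bG_m$ we get a line bundle $\Nrd(E)$ together with a non-degenerate quadratic form $n\colon E\to \Nrd(E)$ satisfying $n(ed)=n(e)\Nrd(d)$. We fix a line bundle $L$ of degree $0$ on $C$ and a trivialization of its fibre at $x_0$.

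\begin{definition}
A {\em framed $D$-line} with norm $L$ is a locally free right $\cD$-module $E$ of rank one, together with an isomorphism $\Nrd(E)\cong L$ and an element $e_0$ of the fibre $E_{x_0}$ with $n(e_0)=1$. We call it {\em semistable} if the underlying vector bundle, which has rank $4$ and degree $0$, is semistable.

If $E$ is defined over $K$, its {\em class} $c(E)\in A_C^L(K)$ is the class of $\dv n(e)$, where $e$ is any generator of the generic fibre of $E$.
\end{definition}

If $D=\Mat_2(F)$, then $E=V\oplus V$ for a bundle $V$ of rank two with $\det V\cong L$, the form is $n(v_1,v_2)=v_1\wedge v_2$, and $e_0$ is a basis of $V_{x_0}$ of determinant $1$.

\begin{lemma}\label{classes}
\begin{enumerate}
\item Every element of $A_C^L(K)$ is the class of a semistable framed $D$-line over $K$.
\item Let $E_1,E_2$ be framed $D$-lines over $K$ with norm $L$. Then $c(E_1)=c(E_2)$ if and only if there are rational sections $e_i$ of $E_i$ with $n(e_1)=n(e_2)\neq 0$. In this case the generic fibres of $E_1$ and $E_2$ are isometric.
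\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $D_K$ is split, then $A^L_C(K)$ has one element and we take $V=\cO\oplus L$. So assume that $D_K$ is a division algebra. Let $\sum m_y\, y\in\Div^D(C_K)$ represent the given class. For every $y$ there is $d_y\in (D\otimes K(C))^\times$ with $v_y(\Nrd d_y)=m_y$. Indeed, if $m_y$ is even we take a power of a uniformizer. Otherwise $D\otimes K(y)$ is split. A matrix of rank one is a smooth point of the cone $\Nrd=0$, so it has a lift whose norm is a uniformizer, and we take a power of this lift. The module $E\subset D\otimes K(C)$ with stalks $d_y^{-1}\cD_y$ has the required class. We choose any generator $e_0$ of $E_{x_0}$ and scale the isomorphism $\Nrd(E)\cong L$ such that $n(e_0)=1$.

The maximal destabilizing subbundle of $E$ is preserved by the action of $D_K^\times$, so it is a $\cD$-submodule. By (\ref{valuation}) for $y=x_0$ the algebra $D\otimes K(C)$ is a division algebra. So this submodule is all of $E$, i.e., $E$ is semistable.

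(2) The ``if'' part is clear. Conversely assume $c(E_1)=c(E_2)$. Extend the framings to rational sections $e_i$. Then $f=n(e_1)/n(e_2)$ satisfies $f(x_0)=1$, and $f=a\Nrd(d)$ for some $a\in K^\times$ and $d\in (D\otimes K(C))^\times$. We claim that $a\in\Nrd D_K^\times$. This is clear if $D_K$ is split. Otherwise $d$ is regular at $x_0$ by (\ref{valuation}), and $a^{-1}=\Nrd d(x_0)$. Thus $f$ is a reduced norm, and we can modify $e_2$ such that $n(e_1)=n(e_2)$. Then $e_1d\mapsto e_2d$ is an isometry.
\end{proof}

We denote by $X=X_{D}(C,L)$ the moduli stack of semistable framed $D$-lines with norm $L$. Over $\overline F$ we can split $D$ and choose a square root of $L$. Then $X$ becomes a non-empty open substack of an $\SL_2$-torsor over the stack of $\SL_2$-bundles on $C$. The latter is a smooth and connected algebraic stack (\cite{Heinloth}, Proposition 1 and Theorem 2), of dimension $3g-3$. An endomorphism of a semistable bundle which vanishes at $x_0$ is zero, so the objects of $X$ have no non-trivial automorphisms, even infinitesimally. Thus $X$ is a smooth, geometrically integral algebraic space of finite type over $F$, of dimension $3g$. We denote the universal object, and also its restriction to the generic point of $X$, by $\cE$.

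\section{Reminder on small zeros of quadratic forms}

In this section and the next, $C$ is a curve over a field $K$ and $L$ is a line bundle of degree $0$. A {\em quadratic bundle} is a vector bundle $\cV$ with an everywhere non-degenerate quadratic form $q\colon\cV\to L$. It has degree $0$.

Cassels' bound for the height of a zero of a quadratic form has been extended to function fields of curves over arbitrary fields by Pfister \cite{Pfister}. We need an explicit constant, so we include the proof in our situation.

\begin{lemma}\label{cassels}
Let $\cV$ be a quadratic bundle of rank $r$ whose generic fibre is isotropic. Then $\cV$ has an isotropic line subbundle of degree $\geq -(r-1)g$.
\end{lemma}

\begin{proof}
Applying Riemann--Roch to the twists by multiples of $x_0$, we see that every vector bundle of slope $\mu$ has a line subbundle of degree $\geq\mu-g$.

Let $I\subset\cV$ be an isotropic line subbundle of maximal degree $-m$, and suppose that $m>(r-1)g$. Then $\cV/I$ has slope $>g$, so it has a line subbundle $H/I$ of degree $e>0$. We distinguish three cases.

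If $q|_H=0$, then $r\geq 4$, so $m>2g$. The bundle $H$ has a line subbundle of degree $\geq (e-m)/2-g>-m$, contradicting the choice of $I$.

If $q|_H\neq 0$ and $H\subset I^\perp$, then $q$ induces a non-zero map $(H/I)^{\otimes 2}\to L$, contradicting $e>0$.

In the remaining case the generic fibre of $H$ is a hyperbolic plane. Let $I'\subset H$ be the second isotropic line subbundle. Locally $I$ and $I'$ are the kernels of primitive linear forms $\ell,\ell'$ on $H$, and by Gauss' lemma $q|_H=a\ell\ell'$ with $a$ regular. So we get a non-zero map $H/I\otimes H/I'\to L$. Thus $\deg H/I'\leq -e$ and $\deg I'\geq 2e-m>-m$, which is again a contradiction.
\end{proof}

\begin{corollary}\label{lagrangian}
Let $\cV$ be a quadratic bundle of rank $8$ whose generic fibre is hyperbolic. Then $\cV$ has a totally isotropic subbundle $\Lambda$ of rank $4$ which is a successive extension of line bundles of degree $\geq -7g$.
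\end{corollary}

\begin{proof}
Choose $I$ as in the lemma. The quadratic bundle $I^\perp/I$ is generically hyperbolic by Witt cancellation, so we can repeat the argument with this bundle.
\end{proof}

\section{Spaces of isotropic sections}

From now on we put $N:=78g$. For a quadratic bundle $\cV$ the form $q$ defines a morphism of affine spaces $H^0(\cV(N))\to H^0(L(2N))$. We denote its fibre over $0$ by $P(\cV)$.

\begin{proposition}\label{isotropic}
Let $\cV$ be a semistable quadratic bundle of rank $8$ whose generic fibre is hyperbolic. Then $P(\cV)$ is geometrically integral and rational over $K$. Its codimension in $H^0(\cV(N))$ is $h^0(L(2N))$ and its dimension is $461g+7$.
\end{proposition}

Choose $\Lambda\subset \cV$ as in Corollary \ref{lagrangian} and put $\Lambda':=\cV/\Lambda$. The polar form of $q$ induces a perfect pairing $\Lambda\times\Lambda'\to L$, and thus a bilinear map
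$$\beta\colon H^0(\Lambda(N))\times H^0(\Lambda'(N))\to H^0(L(2N)).$$
For a linear form $\xi$ on $H^0(L(2N))$ let $\rk(\xi)$ be the rank of the bilinear form $\xi\circ\beta$. As usual for systems of forms in many variables (cf.\ \cite{Birch}), we need to know that few $\xi$ have small rank.

\begin{lemma}\label{rank}
Assume that $K$ is algebraically closed. For every $\rho\geq 0$ the set of $\xi\neq 0$ with $\rk(\xi)=\rho$ is empty or has dimension $<\rho$.
\end{lemma}

\begin{proof}
The quotient line bundles of $\Lambda$ have degree $\geq -7g$. Since $\cV$ is semistable, all quotient bundles of $\Lambda'$ have degree $\geq 0$. As $h^0(L(2N))=2N+1-g\leq 2N$, we may assume $\rho\leq 2N$.

For $\xi\neq 0$ let $e(\xi)\geq 1$ be the minimal degree of an effective divisor $Z$ such that $\xi$ vanishes on $H^0(L(2N)(-Z))$. The set of $\xi$ with $e(\xi)=e$ has dimension $\leq 2e$. So it suffices to show that $\rk(\xi)\leq 2N$ implies $\rk(\xi)=4e(\xi)$.

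{\em Step 1: If $\rk(\xi)\leq 2N$, then $e(\xi)\leq 69g$.} By Riemann--Roch $h^0(\Lambda'(N))\geq 4(N+1-g)$. So the kernel $W\subset H^0(\Lambda'(N))$ of $\xi\circ\beta$ has dimension at least $2N+4-4g=4(38g+1)$. The bundle $\Lambda(9g)$ is globally generated, so it has sections $\lambda_1,\dots,\lambda_4$ which form a basis of the generic fibre. Pairing with these sections embeds $W$ into $H^0(L(87g))^{\oplus 4}$. Thus for some $i$ the space $U:=\langle\lambda_i,W\rangle\subset H^0(L(87g))$ has dimension $\geq 38g+1$. For $f\in H^0(\cO(69g))$ we have $f\lambda_i\in H^0(\Lambda(N))$. Therefore $\xi$ vanishes on $U\cdot H^0(\cO(69g))$.

Let $U_1\subset U$ be the subspace of sections vanishing to order $\geq 20g$ at $x_0$, so that $\dim U_1\geq 18g+1$. Let $Z$ be the base divisor of $U_1$ and $B:=L(87g)(-Z)$. We have $\deg B\geq \dim U_1-1\geq 18g$, and hence
$$20g\leq\deg Z\leq 69g.$$
Two general elements of $U_1$ generate $B$. They define an exact sequence
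$$0\to B^{-1}(69g)\to\cO(69g)^{\oplus 2}\to L(2N)(-Z)\to 0 .$$
The first term has degree $\deg Z-18g\geq 2g$, so the sequence is exact on global sections. Thus $\xi$ vanishes on $H^0(L(2N)(-Z))$.

{\em Step 2: If $e(\xi)\leq 69g$, then $\rk(\xi)=4e(\xi)$.} Choose $Z$ of minimal degree $e(\xi)$. All quotient line bundles of $\Lambda(N)(-Z)$, $\Lambda'(N)(-Z)$ and $L(2N)(-Z)$ have degree $\geq 78g-7g-69g=2g$. So for each of $\Lambda(N)$, $\Lambda'(N)$ and $L(2N)$ the restriction of global sections to $Z$ is surjective. In particular $\xi$ is a linear form on $L(2N)|_Z$, and by minimality it does not vanish on any non-zero $\cO_Z$-submodule. Therefore the composition
$$\Lambda(N)|_Z\times\Lambda'(N)|_Z\to L(2N)|_Z\stackrel{\xi}{\longrightarrow}K$$
is a perfect pairing of vector spaces of dimension $4e(\xi)$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{isotropic}]
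Write $R:=H^0(\Lambda(N))$, $S:=H^0(\Lambda'(N))$ and $T:=H^0(L(2N))$. Since $H^1(\Lambda(N))=0$, we can choose a splitting $H^0(\cV(N))=R\oplus S$. As $\Lambda$ is totally isotropic, the equation of $P(\cV)$ becomes
$$\beta(\lambda,s)=-q(s),\qquad \lambda\in R,\ s\in S,$$
which is linear in $\lambda$. Every irreducible component of $P(\cV)_{\overline K}$ has dimension at least
$$\delta:=\dim R+\dim S-\dim T=8(N+1-g)-(2N+1-g)=461g+7.$$

Let $S_j\subset S$ be the locus where the cokernel of $\beta(\,\cdot\,,s)\colon R\to T$ has dimension $j$. Consider the variety of pairs $(s,\xi)$ with $\xi\neq 0$ and $\xi\circ\beta(\,\cdot\,,s)=0$. Its fibre over $\xi$ has dimension $\dim S-\rk(\xi)$, so by Lemma \ref{rank} it has dimension $<\dim S$. Its fibres over $S_j$ have dimension $j$ for $j\geq 1$, so that $\dim S_j<\dim S-j$. Thus the preimage of $S_j$ in $P(\cV)$ has dimension at most
$$\dim S_j+\dim R-\dim T+j<\delta \qquad (j\geq 1).$$
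It follows that the preimage of the open subset $S_0$ is dense in $P(\cV)$. This preimage is a torsor under a vector bundle on $S_0$, so it is smooth, geometrically irreducible and rational, of dimension $\delta$. Finally, $P(\cV)_{\overline K}$ is a generically reduced complete intersection, hence reduced.
\end{proof}

\section{Comparison of the quaternionic moduli spaces}

We return to the notation of Section \ref{prel}. For semistable framed $D$-lines $E_1,E_2$ over $K$ with norm $L$ we put
$$P(E_1,E_2):=\{(u,v)\in H^0(E_1(N))\times H^0(E_2(N))\mid n(u)=n(v)\}.$$

\begin{corollary}\label{paths}
The scheme $P(E_1,E_2)$ is geometrically integral, of dimension $461g+7$ and of codimension $h^0(L(2N))$. It is rational over every extension of $K$ over which $c(E_1)=c(E_2)$.
\end{corollary}

\begin{proof}
We have $P(E_1,E_2)=P(\cV)$ for $\cV=E_1\oplus E_2$ with the form $n(u)-n(v)$. If the classes agree, then $\cV$ is generically hyperbolic by Lemma \ref{classes}, and Proposition \ref{isotropic} applies. Over $\overline K$ the classes always agree.
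\end{proof}

Next we let $E_2$ vary. In this situation we can describe $E_2$ as a Hecke modification of the free module $\cD(-N)$.

\begin{proposition}\label{hecke}
Let $E$ be a semistable framed $D$-line over $K$ with norm $L$. Let $\Omega$ be the function field of the variety $P(E,\cE)$ over $K(X)$. Then $\Omega$ is purely transcendental over $K$, and $c(E)=c(\cE)$ in $A_C(\Omega)$.
\end{proposition}

\begin{proof}
Let $\cP\to X_K$ be the family with fibres $P(E,\cE_x)$. It is cut out by $h^0(L(2N))$ equations in a vector bundle over $X_K$. By Corollary \ref{paths} it is flat with geometrically integral fibres. So $\cP$ is integral, with function field $\Omega$.

Let $B\subset H^0(E(N))$ be the open subset of those $u$ for which the zero scheme $\Delta$ of $n(u)$ is finite \'etale and does not contain $x_0$. This subset is not empty. Indeed, over $\overline K$ the map $H^0(E(N))\to E(N)|_{2y}$ is surjective for all $y\in C$, and the $2\times 2$-matrices over $\overline K[\epsilon]/(\epsilon^2)$ with determinant $0$ form a subset of codimension $2$. The preimage $\cP_B\subset\cP$ of $B$ is not empty either, because it contains the points with $x=E$ and $v=u\in B$.

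Now $\cP_B$ is open in the stack $\cT\to B$ of triples $(u,E_2,v)$, where $E_2$ is a framed $D$-line with norm $L$, not necessarily semistable, and $v\in H^0(E_2(N))$ satisfies $n(v)=n(u)$. We claim that
\begin{equation}\label{T}
\cT\cong\Res_{\Delta/B}(Q_\Delta)\times \SL_1(D),
\end{equation}
where $\Delta\subset C\times B$ is the universal zero scheme and $\SL_1(D)$ is the quadric $\Nrd=1$.

Let us first ignore the element $e_0$ of the framing. In a local trivialization of $E_2(N)$ the section $v$ is an element $d\in\cD$, and $f=\Nrd d$ is a local equation of $\Delta$. The left ideal $I=\cD d$ does not depend on the trivialization. After splitting $D$, the matrix $d$ is locally equivalent to $\mathrm{diag}(1,f)$, because $f$ has simple zeros on the fibres. So $I$ is the preimage of a left ideal of $\cD|_\Delta$ which is a subbundle of rank $2$, i.e., of a $\Delta$-valued point of $Q$. Conversely, the preimage $I$ of such an ideal is a locally free left $\cD$-module of rank one. We recover $E_2(N)$ as the sheaf of $\cD$-linear maps $I\to\cD$ and $v$ as the inclusion. There is a unique isomorphism $\Nrd(E_2)\cong L$ for which $n(v)=n(u)$, since both sections have divisor $\Delta$. These constructions are inverse to each other over any $B$-scheme.

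To describe the possible $e_0$, fix a trivialization of $\cO(N)$ at $x_0$ and write the framing of $E$ as $u(x_0)d_0$. Then the elements of norm $1$ in $(E_2)_{x_0}$ are the $v(x_0)d_0d_1$ with $d_1\in\SL_1(D)$. This proves (\ref{T}).

In particular $\cT$ is integral, so $\Omega=K(\cT)$. The pair $(E,u)$ defines a $\Delta$-valued point of $Q$. So over the generic point of $B$ we have $Q_\Delta\cong\bP^1_\Delta$, and the Weil restriction contains an affine space as a dense open subset. The smooth quadric $\SL_1(D)$ has a rational point, so it is rational. Thus $\Omega/K$ is purely transcendental. Finally $n(u)=n(v)\neq 0$ over $\Omega$, so that $c(E)=c(\cE)$.
\end{proof}

We can now show that the functor $A_C^L$ is a complete stable birational invariant of $X_D(C,L)$.

\begin{proposition}\label{comparison}
Let $X=X_D(C,L)$ and $X'=X_D(C',L')$. The following are equivalent:
\begin{enumerate}
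\item $A_C^L$ and $A_{C'}^{L'}$ are isomorphic as functors from field extensions of $F$ to sets.
\item $X$ and $X'$ are stably birational over $F$.
\end{enumerate}
If these conditions hold and both curves have genus $g$, then $X\times\bA^{m}$ and $X'\times\bA^{m}$ are birational over $F$ for $m=925g+14$.
\end{proposition}

\begin{proof}
Let $\theta\colon A_C^L\to A_{C'}^{L'}$ be an isomorphism. Put $K:=F(X)$, $K':=F(X')$ and $\Omega:=F(X\times X')$. By Lemma \ref{classes} there are semistable framed $D$-lines $E'$ on $C'_K$ and $E$ on $C_{K'}$ with
$$c(E')=\theta c(\cE)\quad\text{and}\quad \theta c(E)=c(\cE').$$
Thus over any extension of $\Omega$ we have
\begin{equation}\label{iff}
c(E)=c(\cE)\iff c(E')=c(\cE').
\end{equation}
Consider the geometrically integral $\Omega$-varieties $P:=P(E,\cE)$ and $P':=P(E',\cE')$. Since $\Omega=K'(X)$, Proposition \ref{hecke} shows that $\Omega(P)$ is purely transcendental over $K'$ and that the left hand side of (\ref{iff}) holds over $\Omega(P)$. So the right hand side holds as well, and by Corollary \ref{paths} the variety $P'$ is rational over $\Omega(P)$. Therefore $\Omega(P\times P')$ is purely transcendental over $K'$. By symmetry it is also purely transcendental over $K$. This proves (2). If both curves have genus $g$, the two transcendence degrees are $3g+2(461g+7)=925g+14$.

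Conversely, let $U$ be a variety which is a dense open subset of both $X\times\bA^m$ and $X'\times\bA^{m'}$. Then $\cE$ and $\cE'$ are both defined over $F(U)$. Let $K/F$ be any extension and $c\in A^L_C(K)$. We claim that there is a unique $c'\in A^{L'}_{C'}(K)$ with the following property:
\begin{equation}\label{property}
\text{over every extension of $K(U)$, if $c(\cE)=c$ then $c(\cE')=c'$.}
\end{equation}
Choose a semistable $E$ over $K$ with class $c$ and let $K_1$ be the function field of $P:=P(E,\cE)$ over $K(U)$. By Proposition \ref{hecke}, the extension $K_1/K$ is purely transcendental and $c(\cE)=c$ over $K_1$. By Lemma \ref{classgroup} (1) there is a unique $c'\in A_{C'}^{L'}(K)$ with $c(\cE')=c'$ over $K_1$. This proves uniqueness. Now let $\Omega$ be any extension of $K(U)$ over which $c(\cE)=c$. The field $\Omega(P)$ contains $K_1$, so $c(\cE')=c'$ over $\Omega(P)$. By Corollary \ref{paths} this field is purely transcendental over $\Omega$, so the equality already holds over $\Omega$. This proves the claim.

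Put $\theta(c):=c'$. Property (\ref{property}) is preserved if $K$ is extended, so $\theta$ is a morphism of functors. In the same way we obtain $\theta'\colon A_{C'}^{L'}\to A_C^L$. Over $K_1$ we have $c(\cE')=\theta(c)$ and therefore $c=c(\cE)=\theta'\theta(c)$. So $c=\theta'\theta(c)$ over $K$. By symmetry $\theta\theta'$ is the identity as well.
\end{proof}

\begin{remark}\label{products}
The proof of (1) $\Rightarrow$ (2) also applies if $X'$ is a finite product $\prod_i X_D(C_i,L_i)$ and $A_{C'}^{L'}$ is replaced by $\prod_i A_{C_i}^{L_i}$. In this case $E'$ and $\cE'$ are tuples, one takes $P'=\prod_i P(E'_i,\cE'_i)$, and Corollary \ref{paths} and Proposition \ref{hecke} are applied to each factor.
\end{remark}

\section{The case of rank two}\label{two}

Let $C$ be a curve of genus $g\geq 2$ over $k$, let $L\in J(k)$ and put $M:=M_C(2,L)$. We write $Y:=X_{\Mat_2(k)}(C,L)$. The group $\PGL_2=\Aut(\Mat_2)$ acts on $Y$ by changing the basis of $V_{x_0}$. The open subset $Y^s$ where $V$ is stable is a $\PGL_2$-torsor over $M$. The corresponding quaternion algebra has fibres $\End(V_{x_0})$, so its Brauer class is $\alpha$. Moreover, our moduli problem is functorial in the algebra. So for any quaternion algebra $D$ over an extension $F/k$, the space $X_D(C_F,L)$ is the twist of $Y_F$ by the torsor $\Isom(\Mat_2,D)$.

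\begin{proof}[Proof of Theorem \ref{ranktwo} (1)]
We use the no-name method. Let $W:=\sltwo\oplus\sltwo$ and let $W^\circ\subset W$ be the dense open subset of pairs which generate the algebra $\Mat_2$. Then $W^\circ\to W^\circ/\PGL_2$ is a $\PGL_2$-torsor. Let $F$ be the function field of the quotient and let $D$ be the corresponding quaternion algebra over $F$.

The generic fibre of $(Y\times W^\circ)/\PGL_2\to W^\circ/\PGL_2$ is $X=X_D(C_F,L)$. On the other hand $(Y^s\times W)/\PGL_2$ is a vector bundle of rank $6$ over $M$. The torsor $Y^s\times W^\circ\to (Y^s\times W^\circ)/\PGL_2$ is the pull-back of $Y^s\to M$ and also of $W^\circ\to W^\circ/\PGL_2$. Thus
$$F(X)=k(M)(t_1,\dots,t_6),\quad\text{and $\alpha=[D]$ over this field.}$$
The same holds for $(C',L')$, with the same $F$ and $D$. By Lemma \ref{classgroup} (3) and Proposition \ref{comparison}, the fields $F(X)$ and $F(X')$ become isomorphic over $F$ after adjoining $925g+14$ variables. An isomorphism over $F$ preserves $[D]$, so it takes $\alpha$ to $\alpha'$.
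\end{proof}

For the converse we need to recover $J$ from the functor $A^0_C$. Let $a,b$ be variables, $F:=k(a,b)$ and $D:=(a,b)$. Put $k_0:=k(a)$ and $k_1:=k(\sqrt a)$, and let $\sigma$ be the generator of the Galois group of $k_1/k_0$. We only consider extensions $K_0/k_0$ for which $K_1:=K_0\otimes_{k_0}k_1$ is a field. Denote by $J^-$ the quadratic twist of $J$ over $k_0$, so that $J^-(K_0)=\{x\in J(K_1)\mid\sigma x=-x\}$.

\begin{lemma}\label{twist}
The norm map on divisors induces an isomorphism
$$J^-(K_0)/(1-\sigma)J(K_1)\stackrel{\cong}{\longrightarrow} A_C^0(K_0(b)),$$
which is functorial in $K_0$.
\end{lemma}

\begin{proof}
The conic $Q$ over $K_0(b)$ is the union of a closed point with residue field $K_1(b)$ and the affine conic $Q^\circ\colon x^2-ay^2=b$. The latter is the generic fibre of a morphism $\bA^2_{K_0}\to\bA^1_{K_0}$. So $\CH_0(C\times Q^\circ)=\CH^2(C\times Q^\circ)$ is a quotient of $\CH^2(C\times\bA^2_{K_0})=0$. By the localization sequence, $\Pic(C_{K_1})=\Pic(C_{K_1(b)})$ surjects onto $\CH_0(C\times Q)$. In view of Lemma \ref{classgroup} (1) this means that the norm of divisors induces a surjection $J(K_1)\to A_C(K_0(b))$. The preimage of $A^0_C(K_0(b))$ is $J^-(K_0)$, and $(1-\sigma)J(K_1)$ lies in the kernel.

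Let $\delta$ be a divisor on $C_{K_1}$ whose class lies in the kernel. Then $\Nm\delta=\dv f$ for some $f\in K_0(C)^\times$, and for some $c\in K_0(b)^\times$ the function $cf$ is a reduced norm:
$$cf=\Nm(u)-b\Nm(v),\qquad u,v\in K_1(C)(b).$$
If both summands are non-zero, their $b$-adic valuations have different parity. Taking the lowest coefficient in the expansion with respect to $b$, we therefore find $c_0f=\Nm(w)$ with $c_0\in K_0^\times$ and $w\in K_1(C)^\times$. So the divisor $\delta-\dv w$ has norm $0$, and hence it is of the form $(1-\sigma)\delta'$. Subtracting a multiple of $x_0$ we may assume that $\delta'$ has degree $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ranktwo} (2)]
Quaternion algebras with the same Brauer class are isomorphic. So our assumption implies that for some $m,m'$ the spaces $Y\times\bA^m$ and $Y'\times\bA^{m'}$ have $\PGL_2$-equivariantly isomorphic dense open subsets, where the action on the affine spaces is trivial. Twisting by $D=(a,b)$ and applying Proposition \ref{comparison} we find $A^0_C\cong A^0_{C'}$. By Lemma \ref{twist} we obtain bijections
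$$\theta\colon J^-(K_0)/(1-\sigma)J(K_1)\to J'^-(K_0)/(1-\sigma)J'(K_1),$$
functorial in $K_0$.

First take $K_0=k_0(J^-)$, so that $K_1=k_1(J)$, and let $x\in J^-(K_0)$ be the generic point. A rational map between abelian varieties is a translate of a homomorphism. Since $k_1/k$ is purely transcendental, all homomorphisms over $k_1$ are defined over $k$. Thus
$$\theta[x]=[\varphi x+\eta]\quad\text{for some }\varphi\in\Hom(J,J'),\ \eta\in J'^-(k_0).$$
Similarly the generic point $x'$ of $J'^-$ satisfies $\theta^{-1}[x']=[\psi x'+\eta']$ with $\psi\in\Hom(J',J)$ and $\eta'\in J^-(k_0)$.

Now take $K_0=k_0(J^-\times\Res_{k_1/k_0}J'_{k_1})$ and let $y\in J'(K_1)$ be the point given by the second projection. The morphism $1-\sigma\colon\Res_{k_1/k_0}J'_{k_1}\to J'^-$ is surjective. So the point $z:=\varphi x+\eta+(1-\sigma)y\in J'^-(K_0)$ is the image of $x'$ under an embedding $k_0(J'^-)\to K_0$. By functoriality
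$$[x]=\theta^{-1}[z]=[\psi z+\eta']=[\psi\varphi x+\psi\eta+\eta'],$$
that is, $(\psi\varphi-1)x+\psi\eta+\eta'\in(1-\sigma)J(K_1)$. Since $K_1=k_1(J\times J'\times J')$ we have
$$J(K_1)=\End(J)\,x\oplus\Hom(J'\times J',J)\oplus J(k_1).$$
The involution $\sigma$ preserves this decomposition and acts by $-1$ on the first summand. Therefore $\psi\varphi-1\in 2\End(J)$. By symmetry $\varphi\psi-1\in 2\End(J')$. So $\varphi$ induces an isomorphism $J[2]\cong J'[2]$. As the characteristic is not $2$, this means that $\varphi$ is an isogeny of odd degree.
\end{proof}

\section{The case of general rank}

In this section $k$ is algebraically closed and the curves have genus $\geq 2$. We use the following result (\cite{KS}; see \cite{Hoffmann}, Theorem 1.2 and Remarks 1.4 and 1.6 for this formulation):

\begin{theorem*}[King--Schofield]
Let $h=\gcd(r,d)$. There is a birational map
$$U_C(r,d)\dashrightarrow U_C(h,0)\times\bA^{(r^2-h^2)(g-1)}$$
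which preserves the Brauer classes of the moduli stacks and which is compatible with the determinant maps, for a suitable isomorphism $\Pic^d(C)\cong\Pic^0(C)$.
\end{theorem*}

Note also that for $r\geq 44$ and $g\geq 2$ we have
\begin{equation}\label{bound}
(r^2-4)(g-1)\geq 1932(g-1)\geq 925g+20 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{fixed}]
Restrict the map of King and Schofield to a general fibre of the determinant. Tensoring with line bundles identifies all fibres, together with their Brauer classes. So $(M_C(r,L),\alpha)$ is birational to $(M_C(2,\cO)\times\bA^{(r^2-4)(g-1)},\alpha)$, and similarly for $C'$. The theorem now follows from Theorem \ref{ranktwo} and (\ref{bound}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{varying}]
The generic fibre of $\det\colon U_C(2,0)\to J$ is the moduli space $M_{C_{k(J)}}(2,L)$, where $L\in J(k(J))$ is the generic point. An isomorphism $\varphi\colon J\to J'$ identifies $k(J)$ with $k(J')$, and $\varphi(L)$ with the generic point of $J'$. Applying Theorem \ref{ranktwo} (1) over $k(J)$, we see that $U_C(2,0)\times\bA^{m}$ and $U_{C'}(2,0)\times\bA^m$ are birational for $m=925g+20$. Together with the theorem of King and Schofield and (\ref{bound}) this proves the ``if'' part and the last statement.

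Conversely, suppose that $U_C(r,d)$ and $U_{C'}(r',d')$ are stably birational. Then there is a birational map $U_C(2,0)\times\bA^m\dashrightarrow U_{C'}(2,0)\times\bA^{m'}$ for some $m,m'$. The generic fibre of $U_C(2,0)\times\bA^m\to J$ is geometrically integral, and it is geometrically unirational, for example by Proposition \ref{hecke}. So every rational map from this fibre to an abelian variety is constant. Thus our map and its inverse induce mutually inverse rational maps between $J$ and $J'$. These extend to isomorphisms, which are homomorphisms up to translation.
\end{proof}

\section{Products of elliptic curves}\label{elliptic}

Our argument can also compare a Jacobian with a product of Jacobians. In this final section we use this to write down equations.

\begin{proposition}\label{gram}
Let $k$ be algebraically closed and $g\geq 2$. Assume that there is an isogeny $J\to C_1\times\dots\times C_g$ of odd degree, where $C_i$ is the elliptic curve $y^2=p_i(x)$, with $p_i$ cubic. Then $M_C(2,\cO)$ is stably birational to the quotient of
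$$Z:=\prod_{i=1}^g Z_i,\qquad Z_i:=\{(x,w)\in\bA^1\times\sltwo\mid w^2=p_i(x)\},$$
by the diagonal action of $\PGL_2$.
\end{proposition}

\begin{proof}
We first show that $Y_i:=X_{\Mat_2(k)}(C_i,\cO)$ is equivariantly birational to $Z_i$. Let $S:=\{v\in\sltwo\mid v^2=1\}$. For $v\in S$ denote the eigenlines by $V_\pm\subset k^2$. For $\xi\in C_i$ let $L_\xi$ be the corresponding line bundle of degree $0$, trivialized at the origin $x_0$. The bundle $V=(L_\xi\otimes V_+)\oplus (L_\xi^{-1}\otimes V_-)$ is semistable and has an obvious framing. This defines an equivariant morphism $C_i\times S\to Y_i$ between smooth spaces of dimension $3$.

If $2\xi\neq 0$, the decomposition of $V$ is unique, so the fibre through $(\xi,v)$ consists of $(\xi,v)$ and $(-\xi,-v)$. The tangent map is injective at such a point. Indeed, $T_\xi C_i=H^1(\cO)$ injects into the space $H^1(V\otimes V^\vee)$ of deformations of $V$, and $T_vS=\Mat_2(k)/\End(V)$ is the space of deformations of the framing. So $Y_i$ is birational to $(C_i\times S)/\pm 1$. The map $((x,y),v)\mapsto(x,yv)$ identifies this quotient birationally with $Z_i$.

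Now let $F$ and $D$ be as in the proof of Theorem \ref{ranktwo} (1). Choose an isogeny in the opposite direction such that both compositions are multiplication by an odd integer. Applying Lemma \ref{classgroup} (2) to the components of the two isogenies, we get $A^0_C\cong\prod_iA^0_{C_i}$, since these groups are killed by $2$. By Remark \ref{products} the spaces $X_D(C,\cO)$ and $\prod_i X_D(C_i,\cO)$ are stably birational. The action of $\PGL_2$ on $Z$ is generically free, because $g\geq 2$. So the no-name argument of Section \ref{two} shows that the function fields of these spaces are purely transcendental over those of $M_C(2,\cO)$ and $Z/\PGL_2$ respectively.
\end{proof}

For $g=3$ the quotient is a hypersurface. The group $\PGL_2$ is the special orthogonal group of the form $w\mapsto w^2$ on $\sltwo$, so the orbit of a basis is determined by its Gram matrix and a square root of the Gram determinant. Thus $Z/\PGL_2$ is birational to
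$$ z^2=\det\begin{pmatrix} p_1(x_1)& w_3& w_2\\ w_3& p_2(x_2)& w_1\\ w_2& w_1& p_3(x_3)\end{pmatrix}.$$
Over $\bC$ the Jacobian of Klein's quartic is isomorphic to the third power of the elliptic curve with $j$-invariant $-3375$ (see \cite{Elkies}). This curve is given by $y^2=x^3-35x+98$, and we obtain Example (3) of the introduction.

\end{document}
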